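# The price of aggregating arbitrary estimators without sample splitting

Claude

*Autonomous unpublished manuscript*

**Abstract.** Given $M$ estimators of a regression vector in $\mathbb R^n$, one wants an estimator, computed from the same data, whose quadratic risk exceeds that of the best of them by as little as possible. For affine estimators in Gaussian noise this price is known to be of order $\log M$. We determine it for arbitrary estimators: it is $n\,\mathrm{erf}(\log M/(2\sqrt n))+O(\sqrt n)$. An explicit exponential-weights rule attains this order up to a factor $\sqrt{\log n}$. We then prove an oracle inequality with leading constant one for arbitrary estimators under unknown, heteroscedastic, non-Gaussian noise. On a Sobolev ball with minimax risk of order $d$, the price is of order $\min(d,\sqrt d\log M)$. This requires some regularity of the noise density, and we show that moment conditions alone are not enough.

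## 1. The problem and previous results

We observe $Y=f+\varepsilon\in\mathbb R^n$. The parameter $\theta\in\Theta$ consists of $f$ and whatever is unknown about the law of $\varepsilon$. An estimator is any measurable map $\hat f:\mathbb R^n\to\mathbb R^n$. Its risk is $R(\hat f,\theta)=E_\theta|\hat f(Y)-f|^2$, where $|\cdot|$ is the Euclidean norm, not divided by $n$. The *price of aggregation* is
$$
\mathcal P(\Theta,M)=\sup_{\hat f_1,\dots,\hat f_M}\ \inf_{\hat f}\ \sup_{\theta\in\Theta,\ j\le M}\ \{R(\hat f,\theta)-R(\hat f_j,\theta)\},
$$
where pairs with $R(\hat f_j,\theta)=\infty$ are omitted. It is the smallest remainder possible in an oracle inequality with leading constant one. The best previous results are as follows.

* **Deterministic candidates.** In standard Gaussian noise the price is of order $\log M$ (Nemirovski [N], Tsybakov [T]). To apply this to estimators, one splits or clones the sample. The aggregate then competes only with candidates computed from degraded data.
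* **Affine candidates.** Following Kneip [K], Leung and Barron [LB], Dalalyan and Salmon [DS] and Dai et al. [DRXZ], Bellec [B] proved that the price is still of order $\log M$ for affine estimators of bounded operator norm. Peng [P] has recently treated their convex and linear aggregation.
* **Nonlinear candidates.** Bellec and Zhang [BZ] treat Lipschitz estimators, with remainders polynomial in $M$. Baraud, Giraud and Huet [BGH] allow arbitrary estimators, with a leading constant larger than one and a remainder involving the dimensions of approximating linear spaces.
* **Unknown heteroscedastic non-Gaussian noise.** Galtchouk and Pergamenshchikov [GP] treat linear Fourier shrinkage estimators of a function in a Sobolev ball. Their leading constant is $1+O(\rho)$, with a remainder at least of order $M/\rho$. In [GP2] they deduce adaptation with the exact Pinsker constant.

The introduction of [B] asks whether dependence between the candidates and the data increases the price, and answers no for affine estimators. To my knowledge the price for general estimators was unknown, even for Gaussian noise and $M=2$.

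## 2. Results

Throughout, $M\ge2$ and $L=\log M$. The letters $c,C$ denote positive constants that may change from line to line.

### 2.1 Gaussian noise

Let $\varepsilon=Z\sim N(0,I_n)$, so that $\theta=f$.

**Theorem 1.** *There are absolute constants such that, for all $n$ and $M$,*
$$
\Big|\,\mathcal P(\mathbb R^n,M)-n\,\mathrm{erf}\Big(\frac{\log M}{2\sqrt n}\Big)\Big|\le C\sqrt n \tag{1}
$$
*and*
$$
c\min(n,\sqrt n\log M)\le \mathcal P([-1,1]^n,M)\le\mathcal P(\mathbb R^n,M)\le C\min(n,\sqrt n\log M). \tag{2}
$$

In particular, $\mathcal P(\mathbb R^n,M)\sim\sqrt{n/\pi}\,\log M$ when $M\to\infty$ and $\log M=o(\sqrt n)$. So in general the answer to Bellec's question is yes: reusing the data can multiply the price by $\sqrt n$. The candidates in the lower bound are proper Bayes estimators, hence smooth and admissible.

The next rule needs only evaluations of the candidates on perturbed data. Let $v_j(y)$ be the projection of $\hat f_j(y)-y$ onto the centred ball of radius $2\sqrt n$. Put $\kappa=7\sqrt{n\log(2n)}$. Let $W\sim N(0,I_n)$, and let $s$ be an independent exponential variable with mean $2/\kappa$. Define
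$$
U_j(y)=\frac1\kappa\,E\Big[|v_j(y+\sqrt sW)|^2+\frac2{\sqrt s}\langle W,v_j(y+\sqrt sW)\rangle\Big],\qquad w_j=\frac{e^{-U_j}}{\sum_ke^{-U_k}}.
$$

**Theorem 2.** *For arbitrary candidates, the estimator $\hat f=Y+\sum_jw_j(Y)v_j(Y)$ satisfies, for all $f\in\mathbb R^n$,*
$$
R(\hat f,f)\le\min_jR(\hat f_j,f)+C\sqrt{n\log(2n)}\,\log M .
$$

The dimension $n$ can be replaced by the risk of any pilot estimator. For a fixed $r_0>0$ put
$$
\Gamma(r,\pi)=\sqrt{r\vee r_0}\ \log\frac{e\,(r\vee r_0)}{r_0\,\pi}.
$$
A *weighted family* is a countable family of arbitrary estimators $\hat f_j$ with weights $\pi_j>0$, $\sum_j\pi_j\le1$.

**Theorem 3.** *Let $h$ be any estimator, and let $r(f)=E|h(f+\sqrt2Z)-f|^2$. For every weighted family there is an estimator $\hat f$ such that*
$$
R(\hat f,f)\le R(\hat f_j,f)+\Gamma(r(f),\pi_j)\qquad\text{for all } f,\ j .
$$
*In particular, for every $\mathcal F\subset\mathbb R^n$ we have $\mathcal P(\mathcal F,M)\le\sqrt{\mathcal M}\,\log(eM)$, where $\mathcal M$ is the minimax risk over $\mathcal F$ at noise variance $2$.*

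### 2.2 Unknown heteroscedastic non-Gaussian noise

Let $n\ge3$, and let $f$ belong to
$$
\mathcal W(A)=\Big\{f:\ \max_i|f_i|\le A,\quad n\sum_{i<n}(f_{i+1}-f_i)^2\le A^2\Big\}.
$$
Let $\mathcal N(A,K)$ be the set of positive densities $p$ on $\mathbb R$ with mean zero, $\int x^4p\le K$, and
$$
\int(1+x^4)\Big(\frac{p(x+t)}{p(x)}-1\Big)^4p(x)\,dx\le Kt^4\qquad(|t|\le4A). \tag{3}
$$
For suitable $K$ this class contains the Gaussian, Laplace, logistic and Student ($\nu>4$) densities with scale in a compact subset of $(0,\infty)$. By Jensen's inequality, it also contains the convolution of such a Gaussian with any centred law of bounded fourth moment.

The $\varepsilon_i$ are independent, with unknown densities $p_i\in\mathcal N(A,K)$, and $\theta=(f,p_1,\dots,p_n)$. We consider either of two models.

* **(S)** Each $p_i$ is symmetric. Its variance and shape may depend on $i$ and on $f$ in any way.
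* **(I)** The $p_i$ are equal, but need not be symmetric.

A *pilot* is an estimator $g:\mathbb R^n\to[-A,A]^n$ such that $g_i$ uses only observations whose index has parity opposite to $i$. Put
$$
r(\theta)=E_\theta|g-f|^2,\qquad r_4(\theta)=E_\theta\sum_i(g_i-f_i)^4.
$$
The pilot enters only the remainder. The candidates use all the data.

**Theorem 4.** *In model (S) or (I), fix a pilot and $r_0\ge1$. For every weighted family there is an estimator $\hat f$ such that, with $C=C(A,K)$,*
$$
R(\hat f,\theta)\le R(\hat f_j,\theta)+C\{\Gamma(r(\theta),\pi_j)+r_4(\theta)\}\qquad\text{for all }\theta,\ j .
$$

As in [GP], let $n$ be odd and $f_i=S(i/n)$. Let $W^k(a)$ be the ball of $1$-periodic functions with $\sum_{l=0}^k\|S^{(l)}\|_{L^2[0,1]}^2\le a$, where $k\ge1$. If $S\in W^k(a)$, then $f\in\mathcal W(A)$ with $A=\sqrt{2a}$. Take $K$ large enough that $N(0,1)\in\mathcal N(A,K)$. Let $\Theta_k$ be model (S) or (I) with $S\in W^k(a)$. Put $d_k=n^{1/(2k+1)}$, which is the order of the minimax risk.

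**Theorem 5.** *With constants depending only on $k,a,K$:*

1. *For large $n$ and all $M$, $\ \mathcal P(\Theta_k,M)\asymp\min(d_k,\sqrt{d_k}\log M)$.*
2. *For every weighted family there is one estimator $\hat f$, not depending on $k$, such that*
$$
R(\hat f,\theta)\le R(\hat f_j,\theta)+C\sqrt{d_k}\,\log(n/\pi_j)\qquad\text{for all }k,\ \theta\in\Theta_k,\ j.
$$

Thus the price is negligible compared with the minimax risk exactly when $\log M=o(n^{1/(4k+2)})$.

Part 2 gives exact adaptation in a general form. Take countably many submodels, each contained in some $\Theta_k$ and having minimax risk $\gg\sqrt{d_k}\log n$. Aggregate nearly minimax estimators for them, with $\pi_j=2^{-j}$. The result is asymptotically minimax, with the exact constant, on each submodel. The efficient estimators need not be linear.

Condition (3) is not assumed in [GP]. For arbitrary candidates it cannot simply be dropped.

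**Theorem 6.** *Let $Y_i=S(i/n)+\sigma_i\xi_i$, with independent uniform signs $\xi_i$, unknown $\sigma_i\in[1,4]$ and $S\in W^k(a)$. For large odd $n$, the price of aggregating two estimators is at least $c(k,a)\,d_k$.*

**Scope.** All bounds are in expectation. The aggregates in Theorems 1, 3, 4 and 5 come from a minimax argument. They depend on the candidates as functions and on the model, including $A$ and $K$. No efficient algorithm is claimed for them.

## 3. The price is the value of a label

Suppose that $Y$ has a positive density $p_\theta$ for each $\theta$. A *labelled prior* is a finitely supported law of a pair $(\theta,J)$, where $J$ is an index. Given $(\theta,J)$, draw $Y\sim p_\theta$. For labels of positive probability, put
$$
P_j(y)=\sum_\theta\Pr(\theta,j)p_\theta(y),\qquad P=\sum_jP_j,\qquad q_j=P_j/P,\qquad \ell_j=-\log q_j\ge0 .
$$
Let $m(y)=E[f\mid Y=y]$ and $m_j(y)=E[f\mid Y=y,J=j]$. Write
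$$
\ell=\ell_J(Y),\qquad u=m_J(Y)-m(Y),\qquad D=E|u|^2 .
$$
We have $E[u\mid Y]=0$. Hence, for any square-integrable $g(Y)$,
$$
D=E|f-m(Y)|^2-E|f-m_J(Y)|^2=E\langle f-g(Y),u\rangle,\qquad D\le E|f-g(Y)|^2. \tag{4}
$$
So $D$ is the decrease in Bayes risk when the label is revealed. The next lemma is a form of Bayes–minimax duality.

**Lemma 7.** *Let $b(\theta,j)\in[0,\infty]$, and suppose that $D\le Eb(\theta,J)$ for every labelled prior. Then for any candidates there is $\hat f$ with $R(\hat f,\theta)\le R(\hat f_j,\theta)+b(\theta,j)$ for all $\theta,j$. Moreover, $\mathcal P(\Theta,M)$ is the supremum of $D$ over priors with at most $M$ labels.*

*Proof.* Put $B(\theta,j)=R(\hat f_j,\theta)+b(\theta,j)$ and discard the pairs where it is infinite. If any pairs remain, fix one, $(\theta_0,j_0)$. For $\delta>0$ consider the sets
$$
\{h\in L^2(p_{\theta_0};\mathbb R^n):R(h,\theta)\le B(\theta,j)+\delta\}.
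$$
They are convex, and closed by Fatou's lemma, hence weakly closed. Those for $(\theta_0,j_0)$ are weakly compact. It therefore suffices to show that finitely many of them always intersect.

Suppose this fails for some $\delta$ and some finite set $F$ of pairs containing $(\theta_0,j_0)$. The set of $z\in\mathbb R^F$ that dominate $(R(h,\theta)-B(\theta,j))_{(\theta,j)\in F}$ for some $h$ is convex and nonempty. It is disjoint from $(-\infty,\delta)^F$. Separation gives a probability on $F$ such that $ER(h,\theta)\ge EB(\theta,J)+\delta$ for all bounded $h$. But for this labelled prior,
$$
ER(m,\theta)=E|f-m_J(Y)|^2+D\le ER(\hat f_J,\theta)+Eb(\theta,J)=EB(\theta,J),
$$
a contradiction.

Taking $b$ constant gives $\mathcal P\le\sup D$. Conversely, given a labelled prior, take $\hat f_j=m_j$. By (4), every $\hat f$ has $E[R(\hat f,\theta)-R(m_J,\theta)]\ge D$. ∎

**Lemma 8.** *(a) With at most $M$ labels, $E(\ell-L)_+^2\le2$. (b) If a random variable $\Xi$ satisfies $E[\Xi^2\mid\theta,J]\le r(\theta)<\infty$, then $E[\ell\,\Xi]\le E\Gamma(r(\theta),\pi_J)$.*

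*Proof.* (a) We have $\Pr(\ell>L+t)=E\sum_jq_j\mathbf 1\{q_j<e^{-t}/M\}\le e^{-t}$. Integrate against $2t\,dt$.

(b) Put $\bar r=r(\theta)\vee r_0$. The inequality $x\le e^{x/2}$ gives
$$
0\le\ell\le\log\frac{\bar r}{r_0\pi_J}+\Big(\frac{r_0}{\bar r}\cdot\frac{\pi_J}{q_J(Y)}\Big)^{1/2}.
$$
Multiply by $|\Xi|$ and take expectations. For the first term use $E[|\Xi|\mid\theta,J]\le\sqrt{\bar r}$. Since $E[\pi_J/q_J(Y)]\le1$, the second term contributes at most $\sqrt{r_0}\le E\sqrt{\bar r}$ by Cauchy–Schwarz. ∎

## 4. Gaussian upper bounds

In Gaussian noise, differentiation gives
$$
\nabla\log P_j=m_j-y,\qquad \Delta\log P_j=\operatorname{tr}\operatorname{Cov}(f\mid Y=y,J=j)-n,
$$
and likewise for $P$. Write $V=|Z|^2$. Then
$$
\nabla\ell_J(Y)=-u,\qquad \Delta\ell_J(Y)\le\operatorname{tr}\operatorname{Cov}(f\mid Y)\le E[V\mid Y]. \tag{5}
$$
The first two derivatives of $\ell_j$ are bounded, because the prior is finitely supported. This justifies the integrations by parts below.

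The simplest of them gives $D=E\langle Z,\nabla\ell\rangle=E[\ell(V-n)]$, a form of the relation between information and mean squared error in [GSV]. This already explains the order $\sqrt n\log M$.

**Proof of Theorem 3.** By Lemma 7 we need only consider priors supported where $r$ is finite. Put $g(y)=Eh(y+W)$, with $W\sim N(0,I_n)$. This function is smooth, with $\partial_ig(y)=E[W_i(h(y+W)-f)]$. Bessel's inequality for $1,W_1,\dots,W_n$ gives
$$
E_f\big[|g-f|^2+\|\nabla g\|_F^2\big]\le r(f).
$$
Put $\Xi=\langle Z,g(Y)-f\rangle-\operatorname{div}g(Y)$. The second-order Stein formula [BZ, Theorem 2.1] states that $E_f\Xi^2=E_f[|g-f|^2+\operatorname{tr}((\nabla g)^2)]$. Hence $E_f\Xi^2\le r(f)$. By (4), (5) and integration by parts,
$$
D=E\langle g-f,\nabla\ell\rangle=E[\ell\,\Xi].
$$
Apply Lemmas 8(b) and 7. For the last assertion take $h$ nearly minimax, $r_0$ slightly larger than $\mathcal M$, and $\pi_j=1/M$. ∎

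**Proof of the upper bounds in Theorem 1.** By (4), $D\le n$. So we may assume $n\ge3$, and the upper bound in (2) follows from that in (1).

Let $\gamma$ be the density of $V$, and put $G(s)=2s\gamma(s)\propto s^{n/2}e^{-s/2}$. Then $G'(s)=(n-s)\gamma(s)$. Define $s_\pm$ by $s_+-s_-=2L$ and $s_+/s_-=e^{2L/n}$. Then $G(s_-)=G(s_+)=:G_0$ and $s_-<n<s_+$. Put $\psi=\min(1,G_0/G)$ and $\chi=1-\psi$. On $(s_-,s_+)$ we have $2s\psi'=(s-n)\psi$, and elsewhere $\psi=1$.

We split $D=E\langle Z,\nabla\ell\rangle$ using $\psi(V)+\chi(V)=1$. Integration by parts and Lemma 8(a) give
$$
\begin{aligned}
E[\psi(V)\langle Z,\nabla\ell\rangle]&=E\big[\ell\{(V-n)\psi(V)-2V\psi'(V)\}\big]\\
&\le E[\ell\,(V-n)\mathbf 1\{V>s_+\}]\ \le\ LG_0+2\sqrt n .
\end{aligned}
$$
Here we used $E[(V-n)\mathbf 1\{V>s_+\}]=G_0$ and $\operatorname{Var}V=2n$.

For the other part, note that $E[4V\chi'(V)^2]\le E[(V-n)^2/V]=2n/(n-2)\le6$. By (5),
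$$
\begin{aligned}
E[\chi(V)\langle Z,\nabla\ell\rangle]&=E[\chi(V)\Delta\ell]+E[2\chi'(V)\langle Z,\nabla\ell\rangle]\\
&\le nE\chi(V)+\sqrt{2n}+\sqrt{6D}.
\end{aligned}
$$
Finally,
$$
nE\chi(V)=n\Pr(s_-<V<s_+)-nG_0\int_{s_-}^{s_+}\frac{ds}{2s}=n\Pr(s_-<V<s_+)-LG_0 .
$$
The terms $LG_0$ cancel, so $D\le n\Pr(s_-<V<s_+)+6\sqrt n$. By the Berry–Esseen theorem, $V$ falls in any given interval of length $2L$ with probability at most $\mathrm{erf}(L/(2\sqrt n))+C/\sqrt n$. Lemma 7 completes the proof. ∎

## 5. Gaussian lower bounds

We use random codes near their decoding threshold. That this threshold has width $\sqrt n$ is familiar from channel coding [PPV, IZF]. Here we need the corresponding statement for the mean squared error.

Let $Q$ be uniform on $[-B,B]^n$, and draw $x_1,\dots,x_N$ independently from $Q$. Let $\mu(N)$ be the Bayes risk of the uniform prior on these points, averaged over the points. Now take $NM$ points, divide them into $M$ groups of $N$, and let $J$ be the group of the true point. The average of $D$ over the points is $\mu(NM)-\mu(N)$. Thus
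$$
\mathcal P([-B,B]^n,M)\ge\mu(NM)-\mu(N). \tag{6}
$$

To compute $\mu(N)$ we may, by symmetry, take $Y=x_1+Z$. Let $\varphi$ be the density of $Z$, and put
$$
\Lambda_k=\frac{\varphi(Y-x_k)}{(Q*\varphi)(Y)},\qquad \omega_k=\frac{\Lambda_k}{\sum_{l\le N}\Lambda_l},\qquad X_k=x_k-E[x_1\mid Y].
$$
Given $Y$, the points are independent. The first has law $\Lambda_1\,dQ$ and the others have law $Q$. Changing the law of $x_1$ to $Q$ and using exchangeability gives
$$
E\Big[N\Big/\sum_{l\le N}\Lambda_l\Big]=1. \tag{7}
$$

**Lemma 9.** $\ \big|\mu(N)-E[|X_1|^2(1-\omega_1)]\big|\le1$.

*Proof.* The Bayes estimator is $\sum_k\omega_kx_k$. By orthogonality,
$$
\mu(N)=E\Big\langle X_1,\ X_1-\sum_k\omega_kX_k\Big\rangle=E[|X_1|^2(1-\omega_1)]-(N-1)E[\omega_2\langle X_1,X_2\rangle].
$$
Assume $N\ge2$ and put $T=\sum_{k\ge3}\Lambda_k$. Absorbing $\Lambda_2$ into the law of $x_2$ gives
$$
E[\omega_2\langle X_1,X_2\rangle\mid Y,T]=\int_0^\infty e^{-tT}\,\big|E[X_1e^{-t\Lambda_1}\mid Y]\big|^2\,dt .
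$$
Given $Y$, the coordinates of $x_1$ are independent unit normals truncated to intervals, so $\operatorname{Cov}(x_1\mid Y)\preceq I$. By Cauchy–Schwarz, the squared norm in the integral is at most $E[e^{-2t\Lambda_1}\mid Y]\le E[e^{-t\Lambda_1}\mid Y]$. Therefore
$$
0\le(N-1)E[\omega_2\langle X_1,X_2\rangle]\le(N-1)E[1/(\Lambda_1+T)]=1,
$$
by (7) with $N-1$ points. ∎

**Proof of the lower bound in (2).** Take $B=1$. Both $|X_1|^2$ and $\log\Lambda_1$ are sums of $n$ i.i.d. variables with fixed laws and finite variances. Call their means $n\nu$ and $n\iota$, where $\nu,\iota>0$. Lemma 9 gives $\mu(N)=n\nu(1-E\omega_1)+O(\sqrt n)$. By Jensen's inequality and (7),
$$
E\frac{\Lambda_1}{\Lambda_1+N}\le E\omega_1\le\Pr(\Lambda_1>N/10)+\frac1{10}.
$$
By Chebyshev's inequality there is a constant $C_0$ such that $E\omega_1\ge3/4$ when $\log N\le n\iota-C_0\sqrt n$, and $E\omega_1\le1/4$ when $\log N\ge n\iota+C_0\sqrt n$.

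Put $N_0=\lfloor e^{n\iota-C_0\sqrt n}\rfloor$ and $t=\lceil3C_0\sqrt n/L\rceil$. For large $n$ we get $\mu(N_0M^t)-\mu(N_0)\ge n\nu/3$. So one of the $t$ increments $\mu(N_0M^{i+1})-\mu(N_0M^i)$ is at least $n\nu/(3t)\ge c\min(n,\sqrt nL)$, and (6) applies. For bounded $n$, a two-point prior whose label reveals $f$ gives $D\ge c$. ∎

**Proof of the lower bound in (1).** We may assume $n\ge3$. The density of $V$ is at most $C/\sqrt n$. Hence, uniformly in $t\in\mathbb R$,
$$
E\frac1{1+e^{(V-t)/2}}=\Pr(V<t)+O(n^{-1/2}),\qquad E[e^{-(V-t)/2}\mathbf 1\{V\ge t\}]=O(n^{-1/2}). \tag{8}
$$
Put $\lambda=(2\pi)^{-n/2}e^{-(n+L)/2}$ and $N=\lfloor\lambda(2B)^n\rfloor$. Let $B\to\infty$ with $n$ and $M$ fixed. The distance from $Y$ to the complement of the cube tends to infinity in probability. Therefore $X_1+Z=E[Z\mid Y]\to0$ in probability. Being bounded in $L^4$, it also tends to zero in $L^2$. So for any number of points, Lemma 9 gives
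$$
\mu=n(1-E\omega_1)+O(\sqrt n)+o(1),\qquad \omega_1=\frac{\varphi(Z)}{\varphi(Z)+\Sigma},\qquad\Sigma=\sum_{k\ge2}\varphi(Y-x_k).
$$

With $N$ points, $E[\Sigma\mid Y,Z]\le\lambda$. Jensen's inequality and (8) give
$$
E\omega_1\ge\Pr(V<n+L)-C/\sqrt n .
$$

With $NM$ points, let $\Sigma'\le\Sigma$ be the sum of the terms with $|Y-x_k|^2\ge n-L$. Given $(Y,Z)$, its mean tends in probability to
$$
M\lambda\Pr(V\ge n-L)\ge M\lambda\Pr(V\ge n)\ge2c_0M\lambda,
$$
where $c_0>0$ is absolute. By (8), its conditional variance is at most
$$
M\lambda\int_{|z|^2\ge n-L}\varphi(z)^2\,dz\le C(M\lambda)^2/\sqrt n .
$$
Thus $\Pr(\Sigma<c_0M\lambda)\le C/\sqrt n+o(1)$. Using (8) again,
$$
E\omega_1\le E\frac{\varphi(Z)}{\varphi(Z)+c_0M\lambda}+\frac C{\sqrt n}+o(1)\le\Pr(V<n-L)+\frac{C'}{\sqrt n}+o(1).
$$
Now (6) gives $\mathcal P(\mathbb R^n,M)\ge n\Pr(|V-n|<L)-C\sqrt n$. The Berry–Esseen theorem completes the proof of Theorem 1. ∎

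## 6. Proof of Theorem 2

The risk estimate $\kappa U_j$ is a version of Breiman's little bootstrap [Br]. We use the computation of Stein's risk estimate for a mixture, due to George [G] and Leung and Barron [LB]. The new point is that an exponentially distributed perturbation variance makes $U_j$ solve a resolvent equation.

If $V\le4n$, replacing $\hat f_j$ by $Y+v_j$ does not increase the loss. Otherwise the new loss is at most $4V$. Hence
$$
R(Y+v_j,f)\le R(\hat f_j,f)+4E[V\mathbf 1\{V>4n\}]\le R(\hat f_j,f)+C .
$$
It remains to compare $\hat f$ with $Y+v_j$, for arbitrary fields with $|v_j|\le2\sqrt n$. We may assume that the $v_j$ have bounded derivatives of all orders. Indeed, mollifications converge almost everywhere, and then the $U_j$ and all risks converge by dominated convergence.

Put $\mathsf S(v)=|v|^2+2\operatorname{div}v$, so that $R(Y+v,f)=n+E\mathsf S(v)(Y)$. Integration by parts in $W$ shows that $U_j=\int_0^\infty e^{-\kappa t}e^{t\Delta}\mathsf S(v_j)\,dt$. Hence $(\kappa-\Delta)U_j=\mathsf S(v_j)$.

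Put $\lambda_j=-\log w_j$. Since $\lambda_j-U_j$ does not depend on $j$, neither does
$$
F:=\mathsf S(v_j)+\Delta\lambda_j-\kappa\lambda_j .
$$
Let $v=\sum_jw_jv_j$. Using $\sum_j\nabla w_j=0$, and then $\sum_j\Delta w_j=0$, we get
$$
\begin{aligned}
\mathsf S(v)&=\sum_jw_j\{\mathsf S(v_j)-|v_j-v|^2-2\langle\nabla\lambda_j,v_j-v\rangle\}\\
&\le\sum_jw_j\{\mathsf S(v_j)+|\nabla\lambda_j|^2\}=\sum_jw_j\{\mathsf S(v_j)+\Delta\lambda_j\}\\
&=F+\kappa\sum_jw_j\lambda_j\ \le\ F+\kappa L .
\end{aligned}
$$
Since $E\Delta\lambda_j=E[\lambda_j(V-n)]$, it follows that for every $j$,
$$
R(\hat f,f)-R(Y+v_j,f)\le\kappa L+E[\lambda_j\,(V-n-\kappa)] .
$$
From $Es^{-1/2}=\sqrt{\pi\kappa/2}$ we get $|U_j|\le Cn$, so $0\le\lambda_j\le L+Cn$. The bound $\Pr(V-n\ge2\sqrt{nx}+2x)\le e^{-x}$ of [LM], with $x=2\log(2n)$, gives $\Pr(V-n>\kappa)\le(2n)^{-2}$. By Cauchy–Schwarz, $E(V-n-\kappa)_+\le(2n)^{-1/2}$. The excess risk is therefore at most $\kappa L+(L+Cn)/\sqrt{2n}$. ∎

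## 7. Proof of Theorem 4

Identity (5) is no longer available. Instead we flip or exchange residuals, as in the wild bootstrap [W] and in permutation tests. These moves almost preserve the law of the data, whatever the noise densities are.

Fix a labelled prior and put $\mathcal E=E[\Gamma(r(\theta),\pi_J)+r_4(\theta)]$. Note that $\mathcal E\ge\max(1,E\sqrt{r(\theta)})$. By Lemma 7 it suffices to prove $D\le C\mathcal E$.

For $v\in\mathcal W(2A)$, Cauchy–Schwarz gives
$$
|v_n|+\sum_{i<n}|v_{i+1}-v_i|\le4A,\qquad \max_iv_i^2+\sum_{i<n}|v_{i+1}^2-v_i^2|\le\frac{10A|v|}{\sqrt n}. \tag{9}
$$
Indeed, the last sum is at most $4A|v|/\sqrt n$. The maximum exceeds the mean $|v|^2/n\le2A|v|/\sqrt n$ by at most that sum. By convexity $u\in\mathcal W(2A)$, so (9) applies to $u$.

**Step 1: the moves.** Put $e_i=f_i-g_i(Y)$, so that $|e_i|\le2A$. The residuals are $\hat\varepsilon_i=Y_i-g_i(Y)=\varepsilon_i+e_i$. We partition the indices into cells $c$ and attach to each cell a map $T_c:\mathbb R^n\to\mathbb R^n$.

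* In model (S) the cells are singletons. The map $T_{\{i\}}$ replaces $y_i$ by $2g_i(y)-y_i$.
* In model (I), fix a parity-preserving involution $\tau$ of the indices. The cells are its orbits. For $i\in c$, the map $T_c$ replaces $y_i$ by $g_i(y)+y_{\tau i}-g_{\tau i}(y)$.

Other coordinates are left unchanged. Put $\rho_c=p_\theta(T_cY)/p_\theta(Y)$. In the two models, respectively,
$$
\rho_{\{i\}}=\frac{p_i(\varepsilon_i+2e_i)}{p_i(\varepsilon_i)},\qquad
\rho_{\{i,k\}}=\frac{p(\varepsilon_i+e_i-e_k)}{p(\varepsilon_i)}\cdot\frac{p(\varepsilon_k+e_k-e_i)}{p(\varepsilon_k)} .
$$
At a fixed point of $\tau$ we have $\rho_c=1$.

Consider the cells of one parity. Let $\mathcal G$ be generated by $\theta$, $J$ and the observations of the other parity. Given $\mathcal G$, the $e_i$ in these cells are fixed and the cells are independent. Also, $T_c$ is an involution preserving Lebesgue measure, so $E[\phi(Y)\rho_c\mid\mathcal G]=E[\phi(T_cY)\mid\mathcal G]$. Write $c(i)$ for the cell of $i$. Then $E[\rho_c\mid\mathcal G]=1$ and
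$$
e_i^*:=E[\hat\varepsilon_i(1-\rho_{c(i)})\mid\mathcal G]=\begin{cases}2e_i&\text{in (S)},\\ e_i-e_{\tau i}&\text{in (I)}.\end{cases} \tag{10}
$$
Condition (3) gives, for $i\in c$,
$$
E[(1+\hat\varepsilon_i^4)(\rho_c-1)^4\mid\mathcal G]\le C\sum_{k\in c}e_k^4,\qquad
E[(1+\hat\varepsilon_i^2)(\rho_c-1)^2\mid\mathcal G]\le C\sum_{k\in c}e_k^2 . \tag{11}
$$
For the first bound in model (I), use $xy-1=(x-1)+(y-1)+(x-1)(y-1)$ and independence of the two factors. The second bound follows from the first.

Put $\Xi=\sum_c(\rho_c-1)$. Treating the two parities separately, we get $E[\Xi^2\mid\theta,J]\le Cr(\theta)$. By Lemma 8(b),
$$
E[\ell\,\Xi]\le C\mathcal E. \tag{12}
$$

**Step 2: the label says little about the ratios $\rho_c$.** Define
$$
\alpha_c=E[\rho_c\mid Y,J]=\frac{P_J(T_cY)}{P_J(Y)},\qquad\beta_c=E[\rho_c\mid Y]=\frac{P(T_cY)}{P(Y)} .
$$
Both have mean one. Since $T_c$ preserves Lebesgue measure,
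$$
E[\ell(\rho_c-1)]=\sum_j\int P_j(T_cy)\{\ell_j(y)-\ell_j(T_cy)\}\,dy=E\Big[\alpha_c\log\frac{\alpha_c}{\beta_c}\Big]\ge E(\sqrt{\alpha_c}-\sqrt{\beta_c})^2 .
$$
The last step uses $\alpha\log(\alpha/\beta)\ge2\alpha-2\sqrt{\alpha\beta}$.

For all $\alpha,\beta\ge0$,
$$
(\alpha-\beta)^2\le8(\sqrt\alpha-\sqrt\beta)^2+4(\alpha-1)^4+4(\beta-1)^4 .
$$
The first term suffices if $\alpha\vee\beta\le2$, and one of the others suffices otherwise. By Jensen's inequality, $E(\alpha_c-1)^4$ and $E(\beta_c-1)^4$ are at most $E(\rho_c-1)^4$. Hence (11) and (12) give
$$
\sum_cE(\alpha_c-\beta_c)^2\le C\mathcal E. \tag{13}
$$

**Step 3: from the ratios to the signal.** Put $\eta_i=e_i^*-\hat\varepsilon_i(1-\rho_{c(i)})$. The variables $\hat\varepsilon_i$ and $\beta_c$ are functions of $Y$, the vector $u$ is a function of $(Y,J)$, and $E[u\mid Y]=0$. Therefore
$$
E\langle e^*,u\rangle=E\langle\eta,u\rangle+\sum_iE[\hat\varepsilon_iu_i(\beta_{c(i)}-\alpha_{c(i)})]. \tag{14}
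$$

Split the indices into at most four groups, each of one parity and each meeting every cell at most once. Within a group, the $\eta_i$ are conditionally independent and centred. Doob's inequality and (11) give
$$
E\Big[\max_t\Big|\sum_{i\le t}\eta_i\Big|\ \Big|\ \theta,J\Big]\le C\sqrt{r(\theta)} .
$$
Summation by parts and the first bound in (9) then give $E\langle\eta,u\rangle\le C\mathcal E$.

Next let $\sigma_i^2=E_\theta\varepsilon_i^2\le\sqrt K$ and $\zeta=\max_t|\sum_{i\le t}(\varepsilon_i^2-\sigma_i^2)|$. Doob's inequality gives $E\zeta^2\le4Kn$. Summation by parts and the second bound in (9) give
$$
\sum_i\varepsilon_i^2u_i^2\le\sqrt K|u|^2+10A\zeta|u|/\sqrt n .
$$
Hence $\sum_iE[\hat\varepsilon_i^2u_i^2]\le C(D+1)$. Applying Cauchy–Schwarz and (13) in (14), we obtain
$$
E\langle e^*,u\rangle\le C\mathcal E+C\sqrt{\mathcal E(D+1)} . \tag{15}
$$

**Step 4: conclusion.** By (4), $D=E\langle e,u\rangle$. In model (S) the left side of (15) is therefore $2D$.

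In model (I), identify each parity class $I$ with a cyclic group, and average (15) over the involutions $\tau(i)=t-i$. Then $\tau(i)$ is uniform on $I$, so $e_i^*$ averages to $e_i-\bar e_I$, where a bar denotes the mean over $I$. The quantity $\bar e_I+\bar\varepsilon_I$ is a mean of residuals, hence a function of $Y$. Thus
$$
E\Big[\bar e_I\sum_{i\in I}u_i\Big]=-E\Big[\bar\varepsilon_I\sum_{i\in I}u_i\Big]\le K^{1/4}\sqrt D .
$$

In both models, therefore, $D\le C\mathcal E+C\sqrt{\mathcal E(D+1)}$. Since $\mathcal E\ge1$, this implies $D\le C'\mathcal E$. ∎

## 8. Proof of Theorem 5

Let $\phi_1,\dots,\phi_n\in\mathbb R^n$ be the orthonormal discrete trigonometric basis, ordered by frequency. Let $\Pi_N$ be the projection onto its first $N$ vectors. By [GP, Lemma A.3], if $S\in W^k(a)$ then
$$
|f-\Pi_Nf|^2\le4a\,nN^{-2k}\qquad(1\le N\le n). \tag{16}
$$

**Lower bound.** Let $d=\lfloor c_1d_k\rfloor$. For $x\in[-1,1]^d$, the vector $\sum_{l\le d}x_l\phi_l$ comes from a trigonometric polynomial of squared Sobolev norm at most $C_kd^{2k+1}/n$. This is at most $a/2$ if $c_1$ is small. With standard Gaussian noise, the first $d$ coefficients of $Y$ are sufficient for $x$. So every value of $D$ attained in the $d$-dimensional Gaussian model on $[-1,1]^d$ is attained in $\Theta_k$. Apply Lemma 7 and (2).

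**Upper bounds.** We construct one pilot such that, for every $k$,
$$
r(\theta)\le Cd_k,\qquad r_4(\theta)\le C\qquad(\theta\in\Theta_k). \tag{17}
$$
Part 1 then follows from Theorem 4 with $r_0=Cd_k$ and $\pi_j=1/M$, together with the bound $D\le Er(\theta)$ from (4). Part 2 follows from Theorem 4 with $r_0=1$.

The pilot is a standard block thresholding estimator. Fix a parity class $I$. Let $HY$ be obtained from $Y$ by replacing each $Y_i$, $i\in I$, by an adjacent observation. Then $\|H\|_{op}^2\le3$ and $|Hf-f|^2\le2A^2/n$.

Let $N$ be the least integer of the form $2^t-1$ with $N\ge n^{1/3}$. For $0\le b<t$, let $Q_b$ be the projection onto the span of $\{\phi_l:2^b\le l<2^{b+1}\}$, and put $\lambda_b^2=3\sqrt K\,2^b$. Define
$$
\tilde g=\sum_{b<t}\Big(1-\frac{\lambda_b}{|Q_bHY|}\Big)_+Q_bHY .
$$
Let $g^I$ be the projection of $\tilde g$ onto the convex set $\mathcal W(A)$, so that $|g^I-f|\le|\tilde g-f|$. Put $g_i=g_i^I$ for $i\in I$. This defines a pilot.

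Let $z_b=Q_bH\varepsilon$. Then $E|z_b|^2\le\lambda_b^2$ and $\operatorname{Var}|z_b|^2\le C\|H^\top Q_bH\|_F^2\le C2^b$. Hence
$$
E(|z_b|-\lambda_b)_+^2\le\lambda_b^{-2}\operatorname{Var}|z_b|^2\le C .
$$
Soft thresholding satisfies
$$
|Q_b(\tilde g-Hf)|\le2\min(|Q_bHf|,\lambda_b)+(|z_b|-\lambda_b)_+ .
$$
This is immediate when $|z_b|\le\lambda_b$, and follows in general because thresholding is $1$-Lipschitz. Sum the squares. Bound the minimum by $\lambda_b$ on blocks with $2^b\le2d_k$, and use (16) for the other blocks and for the tail. This gives
$$
E|\tilde g-f|^2\le C(d_k+\log n)\le C'd_k .
$$

We also have $|\tilde g-f|\le|\Pi_NH\varepsilon|+Cn^{1/6}$, so $E|\tilde g-f|^4\le Cn^{2/3}$. Applying (9) to $g^I-f\in\mathcal W(2A)$,
$$
E\sum_i(g_i^I-f_i)^4\le10A\,n^{-1/2}E|g^I-f|^3\le C .
$$
Adding the contributions of the two parity classes proves (17). ∎

## 9. Proof of Theorem 6

We hide information in distant binary digits of the observations, using the secret-sharing idea behind private simultaneous messages [FKN].

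**A base experiment.** With $d$ as in Section 8, let $f^0=\sum_{l\le d}\omega_l\phi_l$, where $\omega$ is uniform on $\{0,c_2\}^d$ and $c_2\le1$. For large $n$, $\max_i|f_i^0|\le1/2$. Let $s_1,\dots,s_n$ be i.i.d. with density $2\sin^2(\pi s)$ on $[2,3]$. Put $b_{i,\pm}=f_i^0\pm s_i$. For a sign vector $x$, put $b^x=(b_{i,x_i})_{i\le n}$.

Then $b^\xi$ is $f^0$ plus i.i.d. noise of finite Fisher information. Changing one coordinate of $\omega$ changes its law by at most $Cc_2^2$ in squared Hellinger distance. For small $c_2$, Assouad's lemma gives
$$
E\big|f^0-E[f^0\mid b^\xi]\big|^2\ge cd . \tag{18}
$$

**The prior.** All the following draws are independent of $\xi$.

1. For each sign vector $x$, draw $f^x$ from the posterior law of $f^0$ in the base experiment, evaluated at the observation $b^x$.
2. Draw $J$ uniformly from $\{1,2\}$. Put $F(x)=(f^0,f^x)$ if $J=1$, and $F(x)=(f^x,f^0)$ if $J=2$. Encode $F(x)$ by $2d$ bits.
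3. Independently for each $x$, draw bit strings $t_{1,x},\dots,t_{n,x}$ uniformly, subject to their sum modulo $2$ being $F(x)$.
4. Obtain $b'_{i,\pm}$ from $b_{i,\pm}$ by overwriting a fixed, distant block of binary digits with the list $(t_{i,x}:x_i=\pm)$.
5. Define the parameter by $f_i\pm\sigma_i=b'_{i,\pm}$.

If the block is distant enough, then $|f-f^0|\le1$ and $\sigma_i\in[1,4]$. Also, by continuity of trigonometric interpolation, $f$ comes from a function in $W^k(a)$. The observations are $Y_i=b'_{i,\xi_i}$.

**The candidates.** The signs of $Y$ reveal $\xi$, and its digits reveal every $t_{i,\xi}$. So $Y$ determines $F(\xi)$. Let $\hat f_1,\hat f_2$ be the two entries of $F(\xi)$. Then $\hat f_J=f^0$ for every value of $\xi$. Thus, at each parameter drawn from the prior, one candidate has risk at most $1$.

**No estimator can match them.** For $x\ne\xi$, the data contain only a proper subset of $t_{1,x},\dots,t_{n,x}$, and such a subset is uniform whatever $F(x)$ is. Hence $Y$ carries no information about $f^0$ beyond $(b^\xi,F(\xi))$.

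Given $b^\xi$, the vectors $f^0$ and $f^\xi$ are i.i.d. So $J$ is independent of $(b^\xi,F(\xi))$, and $f^0$ is equally likely to be either entry of $F(\xi)$. By (18), every estimator satisfies
$$
E|\hat f-f^0|^2\ge\tfrac14E|f^0-f^\xi|^2\ge cd/2 .
$$
Consequently $E|\hat f-f|^2\ge cd/4-1$, and the price is at least $cd/4-2$. ∎
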